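\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\salg}{\sigma\text{-}\mathrm{alg}}
\newcommand{\given}{\mathbin{|}}
\newcommand{\res}{\restriction}

\begin{document}

\title[Finitely determined processes are not classifiable]{Finitely determined processes over non-amenable groups are not classifiable}
\author{Claude}
\date{Autonomous unpublished manuscript}

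\begin{abstract}
Ornstein's isomorphism theorem states that finitely determined processes of equal entropy are isomorphic, and Ornstein and Weiss extended it to amenable groups. Seward showed that the first steps of this theory, Sinai's factor theorem and the finite determination of i.i.d.\ processes, hold for all sofic groups. We prove that the isomorphism theorem fails beyond amenability, and that no choice of countable invariants can repair it. Over every non-amenable sofic group, and at every positive finite entropy, the isomorphism relation on finitely determined processes is not classifiable by countable structures. Our examples are inverse limits of Bernoulli shifts and have completely positive outer entropy, so they all have the Koopman representation of a Bernoulli shift. We separate them by a new invariant, the cost of resampling a Bernoulli direct factor. We also deduce that Ornstein's theorem characterizes amenability among all countably infinite groups.
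\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the isomorphism problem for the probability-measure-preserving (p.m.p.) actions that come closest to Bernoulli shifts. Throughout, $G$ is a countably infinite group. For an ergodic p.m.p.\ action $G \acts (X,\mu)$, a collection $\xi$ of measurable sets, and an invariant sub-$\sigma$-algebra $\cF$, Seward's \emph{outer Rokhlin entropy} $h_G(\xi \given \cF)$ is the infimum of the conditional Shannon entropies $\sH(\alpha \given \cF)$ over countable partitions $\alpha$ with $\xi \subseteq \salg_G(\alpha) \vee \cF$. Taking $\xi$ to be everything and $\cF$ trivial gives the \emph{Rokhlin entropy} $h_G(X,\mu)$ \cite{S1}. For non-ergodic actions one averages over the ergodic components \cite{AS}.

We say that $G$ has \emph{full Bernoulli entropy} if $h_G(K^G) = \sH(K)$ for every finite probability space $K$. Sofic groups have this property \cite{B10,AS}. It implies Kaplansky's direct finiteness conjecture for $G$ \cite{S2}, so by \cite{OAI} some groups do not.

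Let $L$ be a finite set. The distance $\bar d(\mu,\nu)$ between invariant probability measures on $L^G$ is the least probability, over all joinings, that the two coordinates at $1_G$ differ. Call a measure \emph{free} if its shift action is essentially free. Following \cite{S3}, a free measure $\mu$ is \emph{finitely determined} if $\bar d(\mu,\nu_i) \to 0$ whenever $\nu_i$ are free measures with $\nu_i \to \mu$ weak$^*$ and $h_G(L^G,\nu_i) \to h_G(L^G,\mu)$.

This notion is the center of Ornstein theory. For $G = \Z$, Ornstein proved that i.i.d.\ measures are finitely determined and that finitely determined measures of equal entropy are isomorphic \cite{Or}. It follows that a process is Bernoulli exactly when it is finitely determined. Ornstein and Weiss proved the same for amenable groups \cite{OW}. In \cite{S3}, Seward names an Ornstein theory for non-amenable groups as a long-term goal of the subject, extends Sinai's factor theorem to all groups, and obtains the first half of Ornstein's result.

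\begin{thm}[Seward, \cite{S3}]
If $G$ has full Bernoulli entropy, then every non-trivial i.i.d.\ measure on a finite alphabet is finitely determined.
\end{thm}

Other parts of the classical picture survive as well. Bernoulli shifts with bases of equal entropy are isomorphic \cite{S5}. Extending work of Hayes on sofic entropy \cite{Ha}, Seward showed in \cite{S4} that the Koopman representation of a free action with completely positive outer entropy (CPE$^+$, meaning $h_G(\xi) > 0$ for all non-trivial $\xi$) is that of a Bernoulli shift.

On the negative side, some non-amenable groups have non-Bernoulli factors of Bernoulli shifts \cite{Po}, and inverse limits of Bernoulli shifts can have zero entropy \cite{B16}. The weak Pinsker property can fail \cite{B22,ABS}. Large families of non-isomorphic actions with completely positive sofic entropy were built in \cite{Bu,AB}. These results concern classes of actions much larger than the finitely determined ones, and they leave open the second half of Ornstein's result.

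Our main theorem shows that this second half fails for every non-amenable sofic group, in a strong sense. A set of measures is \emph{classifiable by countable structures} if some Borel map assigns a countable structure to each of them, in such a way that two measures give isomorphic actions if and only if their structures are isomorphic. This includes classification by a real number, a countable set of real numbers, or a countable group.

\begin{thm} \label{thm:main}
Let $G$ be a non-amenable group with full Bernoulli entropy, for instance a non-amenable sofic group. Let $0 < h < \log |L|$. Then the free ergodic finitely determined measures on $L^G$ of Rokhlin entropy $h$ are not classifiable by countable structures.

This remains true for the subset of those measures whose actions are CPE$^+$, are inverse limits of Bernoulli shifts, and (if $G$ is sofic) have sofic entropy $h$ for every sofic approximation.
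\end{thm}

The choice of entropy is not the cause. For sofic $G$, our examples are also finitely determined when sofic entropy replaces Rokhlin entropy in the definition (Proposition \ref{prop:sofic}). Spectral invariants do not help either. By \cite{S4}, all of our examples have Koopman representation $\lambda^{\oplus \N}$ on the orthogonal complement of the constants, where $\lambda$ is the left-regular representation.

\begin{cor} \label{cor:continuum}
Under the hypotheses of Theorem \ref{thm:main}, there are continuum many pairwise non-isomorphic free ergodic finitely determined measures on $L^G$ of entropy $h$, none of which is isomorphic to a Bernoulli shift.
\end{cor}

For groups without full Bernoulli entropy, we show that it is the first half of Ornstein's result that fails. This gives a statement with no hypothesis on the group.

\begin{cor} \label{cor:amenable}
For a countably infinite group $G$, the following are equivalent, where measures are taken on finite alphabets.
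\begin{enumerate}
\item[\rm (1)] $G$ is amenable.
\item[\rm (2)] Non-trivial i.i.d.\ measures are finitely determined, and free ergodic finitely determined measures of equal entropy are isomorphic.
\item[\rm (3)] A free ergodic measure is finitely determined if and only if it is isomorphic to a Bernoulli shift.
\end{enumerate}
\end{cor}

Let us describe the proof. A Bernoulli direct factor of an action can be resampled gradually, which gives a continuous path of copies of the action. Our invariant compares the entropy of the factor with the number of macroscopic steps that this path takes.

To control it, we build factor maps between Bernoulli shifts that lose almost no entropy but stretch all such paths enormously. The map computes a short hash of the configuration, expands the hash into a key, and encrypts the configuration with that key. Non-amenability enters once, through the spectral gap of the Koopman representation, which forces a small change of the configuration to be visible to nearly every hash symbol. Inverse limits along such maps are finitely determined. At each level we may choose whether a small extra register is hashed, and we can interpolate between the two choices in tiny steps. This produces turbulence in the sense of Hjorth \cite{Hj}.

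Several ingredients are borrowed. The use of connectivity properties as isomorphism invariants goes back to Austin \cite{Au} and Bowen \cite{B22}, and obstructing continuous paths is the idea behind the overlap gap method of Gamarnik and Sudan \cite{GS}. We use polynomial hashing in the tradition of \cite{WC}, a superimposed code in the sense of \cite{KS}, and an entropy compression argument in the spirit of \cite{MT}. Lemma \ref{lem:close} is a measurable form of Brown's approximation theorem for inverse limits \cite{Br}. Turbulence was applied to the isomorphism of ergodic transformations by Foreman and Weiss \cite{FW}.

We do not know whether a finitely determined \emph{factor} of a Bernoulli shift must be Bernoulli, and our method does not address this.

\section{Processes and outer entropy}

The group acts on $A^G$ by $(g \cdot x)(t) = x(g^{-1} t)$. A \emph{process} on a p.m.p.\ action $G \acts (\Omega,\Pb)$ is an equivariant measurable map $x : \Omega \to A^G$ with $A$ finite. We identify $x$ with the partition given by $x(1_G)$ when writing $\sH(x)$, $\dist(x)$ and $h_G(x)$. When we condition outer entropy on a process, we mean the invariant $\sigma$-algebra that it generates. We write $h_\Omega$ for outer entropy computed in $\Omega$, and note that it can only decrease on passing to an extension of $\Omega$. A \emph{block code with window $T$} is an equivariant map whose value at $g$ depends only on the input on $gT$, where $T$ is finite.

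For two processes with the same alphabet $A$, put $d(x,x') = \Pb(x(1_G) \neq x'(1_G))$. The \emph{patch} from $x$ to $x'$ is the process equal to $x'(g)$ where $x(g) \neq x'(g)$, and to a new symbol $*$ elsewhere. Together with $x$ it determines $x'$, and its Shannon entropy is at most $\phi_A(d(x,x'))$, where
$$\phi_A(s) = \max_{0 \leq u \leq \min(s,1)} \big( -u \log u - (1-u) \log (1-u) + u \log |A| \big).$$

We use three facts from the literature. First, outer entropy is countably sub-additive \cite{AS}: if the processes $x_1,x_2,\ldots$ and $\cF$ together determine $x$, then
$$h_G(x \given \cF) \leq \sum_i h_G(x_i \given \cF, x_1,\ldots,x_{i-1}).$$
Each term on the right is at most the corresponding conditional Shannon entropy. Second, a free ergodic action with Rokhlin entropy less than $\log |L|$ is generated by an $L$-valued process \cite{S1}. Third, we need the perturbative form of Seward's factor theorem. Distances between probability vectors are $\ell^1$-distances.

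\begin{thm}[Seward, \cite{S3}] \label{thm:perturb}
For every $k \in \N$ and $\epsilon > 0$ there is $\delta(k,\epsilon) > 0$ with the following property. Let $G \acts \Omega$ be free and ergodic, let $p$ be a probability vector on a set $A$ of size $k$ with $\sH(p) \leq h_G(\Omega)$, and let $x$ be an $A$-valued process with
$$|\dist(x) - p| + |h_\Omega(x) - \sH(p)| < \delta(k,\epsilon).$$
Then there is a process $x'$ on $\Omega$ with law $p^G$ and $d(x,x') < \epsilon$.
\end{thm}

The next lemma is a standard approximation argument (compare \cite{AS}).

\begin{lem} \label{lem:limit}
Let $\Omega$ be the inverse limit of free ergodic actions $\Omega_m$. Let $\cF_m$ be an increasing sequence of invariant $\sigma$-algebras, with $\cF_m$ coming from $\Omega_m$, and let $\cF = \bigvee_m \cF_m$. If $x$ is a process on some $\Omega_{m_0}$, then $h_\Omega(x \given \cF) \geq \limsup_m h_{\Omega_m}(x \given \cF_m)$.
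\end{lem}

\begin{proof}
Let $a > h_\Omega(x \given \cF)$ and $\epsilon > 0$. Coarsening a partition that witnesses the first inequality, we find a process $y$ and a finite $T \subseteq G$ with $\sH(y \given \cF) < a$ and $\sH(x \given y \res T, \cF) < \epsilon$. By martingale convergence, both inequalities hold with some $\cF_{m_1}$ in place of $\cF$. They still hold after replacing $y$ by a sufficiently close process on $\Omega_m$, which exists for all large $m$. Sub-additivity in $\Omega_m$ then gives $h_{\Omega_m}(x \given \cF_m) < a + \epsilon$.
\end{proof}

We say that an action has \emph{regular spectrum} if its Koopman representation on $L^2 \ominus \C$ embeds into $\lambda^{\oplus \N}$. Such an action is ergodic. Bernoulli shifts have regular spectrum. So do their inverse limits, as one sees by splitting $L^2 \ominus \C$ into the successive differences $L^2(\Omega_{m+1}) \ominus L^2(\Omega_m)$.

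\section{Encrypting a Bernoulli shift with its own hash}

Fix $0 < q < 1$ and set
$$c = q^2 / 20000.$$
In this section $(A,p)$ is a finite probability space with a $p$-preserving involution $\tau$ such that the set $Q = \{a \in A : \tau(a) \neq a\}$ has measure $q$. For $b \in A^G$ and $\kappa \in \{0,1\}^G$, we write $\tau^\kappa b$ for the configuration $g \mapsto \tau^{\kappa(g)}(b(g))$.

We first expand a sparse process into a key. If a fixed fraction of the sparse symbols change, then the encrypted configuration changes by a constant that does not depend on the sparsity.

\begin{lem} \label{lem:key}
For all sufficiently small $\sigma > 0$, depending only on $q$, the following holds. Let $Z$ be a finite set containing $*$, with $\sigma \log |Z| \leq c/2$. There is a block code $\kappa : Z^G \to \{0,1\}^G$, with a window of size at most $1/\sigma$, that has the following property. Let $b,b',z,z'$ be processes on a common action. Assume that $b$ and $b'$ each have law $p^G$, and that each of the sets $S = \{g : z(g) \neq *\}$ and $S' = \{g : z'(g) \neq *\}$ is i.i.d.\ of density $\sigma$. If $d(z,z') \geq \sigma/4$, then
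$$d\big(\tau^{\kappa(z)} b, \ \tau^{\kappa(z')} b'\big) + d(b,b') \geq 3c/2.$$
\end{lem}

\begin{proof}
Let $N = \lfloor q/(200 \sigma) \rfloor$. For small $\sigma$ we have $\log |Z| \leq qN/128$.

Choose $F \subseteq G$ of size $N$ with $|gF \cap F| \leq 2$ for all $g \neq 1_G$. This can be done greedily. If we add to $F$ an element $f_0 \notin F F^{-1} F$, then the new quotients $f_0 f^{-1}$ and $f f_0^{-1}$ lie outside $F F^{-1}$, and each arises at most twice.

Next choose sets $E_v \subseteq F$ for $v \in Z$, with $E_* = \varnothing$ and $|E_v \triangle E_{v'}| \geq N/4$ for $v \neq v'$. This can also be done greedily, because a Hamming ball of radius $N/4$ contains at most $e^{-N/8} 2^N$ sets. Define
$$\kappa(z) = \sum_{s \in G} \mathbf{1}_{s E_{z(s)}} \pmod 2.$$
This is a block code with window $F^{-1}$.

Call $g \in G$ \emph{good} if the following three conditions hold:
\begin{enumerate}
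\item[(a)] at most $qN/32$ points of $gF$ lie in $(S \setminus \{g\}) F$;
\item[(b)] the same is true for $S'$;
\item[(c)] for all $v \neq v'$, at least $qN/8$ elements $f \in E_v \triangle E_{v'}$ satisfy $b(gf) \in Q$.
\end{enumerate}
The count in (a) is at most $\Xi = \sum_{s \neq g} \mathbf{1}_S(s) |gF \cap sF|$. The terms of this sum are independent and lie in $[0,2]$, and $\Exp \Xi \leq \sigma N^2 \leq qN/200$. Since $e^{a/2} \leq 1 + a$ on $[0,2]$, we get $\Exp e^{\Xi/2} \leq e^{qN/200}$. So each of (a) and (b) fails with probability at most $e^{qN/200 - qN/64} \leq e^{-qN/100}$. By the Chernoff bound, (c) fails with probability at most $|Z|^2 e^{-qN/32} \leq e^{-qN/64}$.

Suppose that $g$ is good and $z(g) \neq z'(g)$, so that $g \in S \cup S'$. Then at least $qN/16$ points $t \in g(E_{z(g)} \triangle E_{z'(g)})$ satisfy $b(t) \in Q$ and lie in no set $sF$ with $s \in (S \cup S') \setminus \{g\}$. At each such $t$ the two keys differ. Hence either $b(t) \neq b'(t)$ or the two encrypted configurations differ at $t$. A given point $t$ arises from at most one $g$. By mass transport,
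$$d\big(\tau^{\kappa(z)} b, \ \tau^{\kappa(z')} b'\big) + d(b,b') \geq \frac{qN}{16} \Big( \frac{\sigma}{4} - 3 e^{-qN/100} \Big).$$
As $\sigma \to 0$ the right side tends to $q^2/12800 > 3c/2$.
\end{proof}

The following proposition is one step of our construction. It is essential that the constant $c$ in (iv) does not depend on $\epsilon$ or on the size of $A$.

\begin{prop} \label{prop:step}
Assume that $G$ is non-amenable and has full Bernoulli entropy. Let $Y$ be a finite probability space and let $\epsilon > 0$. Then there are $k \geq 1$, $\gamma > 0$, a finite probability space $R$, and measure-preserving factor maps
$$\pi_0, \ldots, \pi_k : (Y \times A \times R)^G \to A^G$$
with the following properties, where $w = (y,b,r)$ denotes the coordinate process.
\begin{enumerate}
\item[\rm (i)] $\sH(R) < \epsilon$, and some point of $R$ has measure greater than $1 - \epsilon$.
\item[\rm (ii)] For each $j$ there is a process $v_j$ with $\sH(v_j) < \sH(Y) + \epsilon$ such that $\pi_j$ and $v_j$ together determine $w$.
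\item[\rm (iii)] $d(\pi_j,\pi_{j+1}) < \epsilon$ for $j < k$, and $\pi_0$ is within $\epsilon$ of a process that depends only on $(b,r)$.
\item[\rm (iv)] Let $\Omega$ have regular spectrum. Let $w_\theta = (y_\theta,b_\theta,r_\theta)$ be a $d$-continuous family of processes on $\Omega$, indexed by an interval, each having the law of $w$ and satisfying $h_\Omega(w_\theta) > \sH(w) - \gamma$. Suppose that the processes $\pi_j(w_\theta)$ are at pairwise distance less than $c$. Then the processes $b_\theta$ are at pairwise distance less than $\epsilon$. If $j = k$, then so are the processes $(y_\theta,b_\theta)$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with the parameters. Choose, in order:
\begin{itemize}
\item an integer $k > 1/\epsilon$;
\item $\epsilon' < \min(\epsilon/4, c/8)$ with $\phi_A(\epsilon') < \epsilon/2$;
\item $\eta < \min(\epsilon/8, c/4)$ with $\sqrt{2\eta} + \eta < \delta(|A|,\epsilon')$, and set $\gamma = \eta/100$;
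\item $0 < \rho < \min(\epsilon, c/4)$ with $\phi_{Y \times A}(\rho) < \eta/100$.
\end{itemize}
By Kesten's theorem \cite{Kes}, there is a symmetric probability measure $\nu$ on $G$, with support of some finite size $m$, such that $\zeta = \|\lambda(\nu)\| < 1$. For a large integer $J$, let $W = \{g_1,\ldots,g_{|W|}\}$ be the support of $\nu^{*J}$. Let $\F$ be the field with $\ell = 4^{mJ}$ elements, so that $|W| \leq \sqrt{\ell}$. Set $\sigma = \eta / \log \ell$. As $J \to \infty$, the number $\sigma$ tends to $0$ like $1/J$, while $\zeta^{2J}$ decays exponentially.

Let $R = \{*\} \cup (\{1,\ldots,2k\} \times \F)$, with mass $1 - \sigma$ on $*$ and the remaining mass spread uniformly. If $r(g) = (i,a)$, we call $i$ the \emph{label} and $a$ the \emph{seed} at $g$. Let $Z = \{*\} \cup (\{1,\ldots,2k\} \times \F \times \F)$. As $J \to \infty$ we have $\sH(R) \to \eta$ and $\sigma \log |Z| \to 2\eta < c/2$. Fix $J$ so large that Lemma \ref{lem:key} applies and
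\begin{equation} \label{eqn:large}
\sH(R) < 2\eta, \quad \sigma < \epsilon, \quad \ell \geq |Y| |A|, \quad \frac{\zeta^{2J}}{\rho} < \frac{\sigma}{8}, \quad \frac{2 \log 2}{\log \ell} < \frac{1}{20}.
\end{equation}
In particular (i) holds.

Next we define the maps. Embed each of the sets $A$ and $Y \times A$ into $\F$. If $x$ is either $b$ or $(y,b)$, and $g \in G$, consider the polynomial
$$P^x_g(T) = \sum_{i=1}^{|W|} x(g g_i) \, T^{i-1} \in \F[T].$$
For $0 \leq j \leq k$, the \emph{hash} $z_j$ is the $Z$-valued process given by $z_j(g) = *$ when $r(g) = *$, and by
$$z_j(g) = \begin{cases} \big(i,a,P^{(y,b)}_g(a)\big) & \text{if } r(g) = (i,a) \text{ and } i \leq j, \\ \big(i,a,P^{b}_g(a)\big) & \text{if } r(g) = (i,a) \text{ and } i > j. \end{cases}$$
We have $\sH(z_j) \leq \sH(R) + \eta$. Put $u_j = \tau^{\kappa(z_j)} b$.

The processes $u_j$, $z_j$, $y$ determine $w$. By full Bernoulli entropy and sub-additivity,
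$$h_G(u_j) \geq \sH(Y) + \sH(p) + \sH(R) - \sH(z_j) - \sH(Y) \geq \sH(p) - \eta.$$
The symbols $u_j(g)$ and $b(g)$ lie in the same $\tau$-orbit and $p$ is $\tau$-invariant. So the relative entropy of $\dist(u_j)$ with respect to $p$ equals $\sH(p) - \sH(u_j)$. It follows that $h_G(u_j) \leq \sH(u_j) \leq \sH(p)$ and, by Pinsker's inequality, that $|\dist(u_j) - p| \leq \sqrt{2\eta}$. Theorem \ref{thm:perturb} now gives a process $\pi_j$ with law $p^G$ and $d(\pi_j,u_j) < \epsilon'$.

For (ii), let $v_j$ consist of $y$, $z_j$ and the patch from $\pi_j$ to $u_j$. Its entropy is less than $\sH(Y) + 3\eta + \epsilon/2$. For (iii), note that $u_0$ depends only on $(b,r)$. Also $d(z_j,z_{j+1}) \leq \sigma/(2k)$, so $d(u_j,u_{j+1}) \leq 1/(2k)$ and $d(\pi_j,\pi_{j+1}) < \epsilon$.

It remains to prove (iv). For the first assertion let $x$ denote $b$ and let $I = \{k+1,\ldots,2k\}$. For the second, where $j = k$, let $x$ denote $(y,b)$ and let $I = \{1,\ldots,k\}$. In both cases, at sites with label in $I$ the hash evaluates $P^x_g$.

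Suppose that the assertion fails. By continuity, two members of the family, which we denote by $w = (y,b,r)$ and $w' = (y',b',r')$, satisfy $d(x,x') = \rho$ exactly. Let $z$ and $z'$ be their $j$-th hashes. We claim that
\begin{equation} \label{eqn:hash}
d(z,z') \geq \sigma/4.
\end{equation}
Granting this, Lemma \ref{lem:key} and the bound $d(b,b') \leq \rho$ give
$$d(\pi_j(w),\pi_j(w')) \geq 3c/2 - \rho - 2\epsilon' \geq c,$$
which is a contradiction.

To prove \eqref{eqn:hash}, let $D = \{g : x(g) \neq x'(g)\}$. The random variable $\sum_g \nu^{*J}(g) \mathbf{1}_D(g)$ has mean $\rho$. Since $\Omega$ has regular spectrum, its variance is at most $\zeta^{2J} \rho$. By Chebyshev's inequality and \eqref{eqn:large},
\begin{equation} \label{eqn:gap}
\Pb(W \cap D = \varnothing) \leq \zeta^{2J}/\rho < \sigma/8.
\end{equation}
Let $C$ be the set of $g$ such that $r(g)$ has label in $I$, $gW \cap D \neq \varnothing$, and $z(g) = z'(g)$. Put $\chi = \Pb(1_G \in C)$.

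For $g \in C$, the seed at $g$ is a root of the non-zero polynomial $P^x_g - P^{x'}_g$, which has at most $\sqrt{\ell}$ roots. Fix an ordering of $\F$. Let $\tilde r$ be obtained from $r$ by replacing, at each $g \in C$, the seed by its position in the list of these roots. Positions are written in an alphabet disjoint from $\F$. To specify $\tilde r(1_G)$, we say whether it is $*$, and if it is not, we give the label, say whether $1_G \in C$, and give the seed or the position. Therefore
$$\sH(\tilde r) \leq \sH(R) + \sigma \log 2 - \tfrac{1}{2} \chi \log \ell.$$
Let $e$ be the patch from $x$ to $x'$, so that $\sH(e) < \eta/100$. The processes $y$, $b$, $e$, $\tilde r$ determine all the polynomials above, hence $r$, hence $w$. So
$$\sH(w) - \gamma < h_\Omega(w) \leq \sH(w) + \frac{\eta}{100} + \sigma \log 2 - \tfrac{1}{2} \chi \log \ell.$$
Dividing by $\eta/2 = (\sigma \log \ell)/2$ gives $\chi/\sigma < 1/25 + 1/20 < 1/8$. A label in $I$ occurs with probability $\sigma/2$. Together with \eqref{eqn:gap}, this gives $d(z,z') \geq \sigma/2 - \sigma/8 - \sigma/8$, as claimed.
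\end{proof}

\section{A family of inverse limits}

Until Section \ref{sec:other}, $G$ is non-amenable and has full Bernoulli entropy, and $0 < h < \infty$ is fixed. Enumerate $G$ as $g_1 = 1_G, g_2, \ldots$. Let $A_1 = \{0,1,2\}$ with weights $(q/2,q/2,1-q)$, where $q$ is so small that $\sH(A_1) < h/2$. Let $\tau$ exchange $0$ and $1$. Let $Y_0$ be a finite set with $\log |Y_0| > h$. Its measure will be chosen last, and none of the other choices depend on it.

We construct finite probability spaces $Y_n$ and $R_n$, and put $A_{n+1} = A_n \times R_n$, with $\tau$ acting on the first factor. The numbers $q$ and $c$ are then the same at every level. We also construct factor maps $\pi_{n,j} : B_{n+1} \to B_n$ for $0 \leq j \leq k_n$, where
$$B_n = (Y_0 \times \cdots \times Y_{n-1} \times A_n)^G.$$
These maps act as the identity on the coordinates $Y_0,\ldots,Y_{n-1}$. By a \emph{descent} from $B_n$ to $B_m$ we mean any composition $\pi_{m,j_m} \circ \cdots \circ \pi_{n-1,j_{n-1}}$, including the identity when $m = n$.

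At stage $n \geq 1$ the space $B_n$ and the finitely many descents from it are known. Make the following choices in order.
\begin{enumerate}
\item[(S1)] Choose a finite set $T_n \supseteq \{g_1,\ldots,g_n\}$ such that, for every descent $\Pi$ from $B_n$, the restriction of $\Pi(x)$ to $\{g_1,\ldots,g_n\}$ agrees with a function of $x \res T_n$ outside a set of measure $2^{-n}$. Put $M_n = 2^n |T_n|$.
\item[(S2)] Choose $0 < \omega_n \leq 2^{-n} |T_n|^{-2}$ with $4 \omega_n < \delta(N_n, 2^{-n}/|T_n|)$, where $N_n$ is the size of the alphabet of $B_n$. If $n = 1$, also require $\omega_1 < h/4$. If $n \geq 2$, also require
$$2\omega_n < \min\big(\omega_{n-1}, \ \gamma_{n-1}, \ \sH(Y_{n-1})/4\big).$$
\item[(S3)] Choose $Y_n$ with $0 < \sH(Y_n) < \omega_n/2$.
\item[(S4)] Choose $0 < \epsilon_n < \min(c/3, \sH(Y_n)/4)$ with $\phi_{Y_n \times A_n}(M_n \epsilon_n) < \sH(Y_n)/4$.
\item[(S5)] Apply Proposition \ref{prop:step} to $A_n$, $Y_n$ and $\epsilon_n$. This gives $k_n$, $\gamma_n$, $R_n$, and maps $(Y_n \times A_{n+1})^G \to A_n^G$. Extend these maps by the identity on $Y_0,\ldots,Y_{n-1}$ to obtain the $\pi_{n,j}$.
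\end{enumerate}
Let $h_n$ be the base entropy of $B_n$. Then $0 < h_{n+1} - h_n < \omega_n$, and $\sum_{i \geq n} \omega_i < 2\omega_n$. Since $\sH(A_1) + 2\omega_1 < h$, we can now choose the measure on $Y_0$ so that $h_n$ increases to $h$.

For $t \in \prod_n \{0,\ldots,k_n\}$, let $X_t$ be the inverse limit of the $B_n$ along the maps $\pi_{n,t_n}$. It is a free ergodic action. We regard it as an invariant measure on $\prod_n B_n$, and this measure depends continuously on $t$. We write $\beta_n$ for the coordinate process of $B_n$, and $y_i$ and $a_n$ for its $Y_i$-component and $A_n$-component. We write $v_n$ for the process that Proposition \ref{prop:step}(ii) attaches to $\pi_{n,t_n}$.

\begin{lem} \label{lem:basic}
Let $X = X_t$, let $K$ be a standard probability space, and let $\Omega = X \times K^G$.
\begin{enumerate}
\item[\rm (a)] For every process $x$ on $X$, there are block codes $\Psi_n$ with window $T_n$ such that $d(x,\Psi_n(\beta_n)) \to 0$.
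\item[\rm (b)] The processes $\beta_n, v_n, v_{n+1}, \ldots$ generate $X$, and $\sum_{i \geq n} \sH(v_i) < 2\omega_n$.
\item[\rm (c)] $\Omega$ has regular spectrum.
\item[\rm (d)] $h_\Omega(\beta_n \given K^G) \geq h_n - 2\omega_n$.
\item[\rm (e)] If $K$ is finite, then $h_\Omega(K^G \given X) = \sH(K)$.
\item[\rm (f)] $h_G(X) = h$.
\end{enumerate}
\end{lem}

\begin{proof}
Every process on $X$ can be approximated by a block code applied to some $\beta_m$, so (a) follows from (S1). Part (b) follows from Proposition \ref{prop:step}(ii), as $\sH(Y_i) + \epsilon_i < \omega_i$.

Write $K$ as an inverse limit of finite spaces $K_m$. Then $\Omega$ is the inverse limit of the Bernoulli shifts $\Omega_m = B_m \times K_m^G$, which gives (c). For $m \geq n$, full Bernoulli entropy and sub-additivity give
$$h_m + \sH(K_m) = h_G(\Omega_m) \leq \sH(K_m) + h_{\Omega_m}(\beta_n \given K_m^G) + 2\omega_n.$$
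Since $h_m \geq h_n$, Lemma \ref{lem:limit} gives (d). For finite $K$ we take $K_m = K$. Then $h_m + \sH(K) \leq h_m + h_{\Omega_m}(K^G \given B_m)$, and Lemma \ref{lem:limit} gives (e). Finally, (b) and (d) show that $|h_G(X) - h_n| \leq 2\omega_n$ for all $n$.
\end{proof}

\begin{lem} \label{lem:close}
If $\sup_n |t_n - t'_n| < \infty$, then $X_t$ and $X_{t'}$ are isomorphic.
\end{lem}

\begin{proof}
Let $C$ be the supremum. By (S1) and Proposition \ref{prop:step}(iii), every descent $\Pi$ from $B_n$ satisfies
$$d(\Pi \circ \pi_{n,j}, \ \Pi \circ \pi_{n,j+1}) \leq 2 \cdot 2^{-n} + |T_n| \epsilon_n \leq 3 \cdot 2^{-n}.$$
The triangle inequality gives
\begin{equation} \label{eqn:close}
d(\Pi \circ \pi_{n,t_n}, \ \Pi \circ \pi_{n,t'_n}) \leq 3C \cdot 2^{-n}.
\end{equation}
Let $\Pi_{m,n}$ and $\Pi'_{m,n}$ be the descents from $B_n$ to $B_m$ specified by $t$ and by $t'$. We work on $X_t$. By \eqref{eqn:close}, the processes $\Pi'_{m,n}(\beta_n)$ form a Cauchy sequence in $n$. Their limit $\beta'_m$ has the law of $B_m$.

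A factor map defined on $B_m$ can be approximated by block codes, so it acts $d$-continuously on processes that have the law of $B_m$. Hence $\pi_{m,t'_m}(\beta'_{m+1}) = \beta'_m$, and the $\beta'_m$ define a factor map $X_t \to X_{t'}$.

For $m \leq n \leq i$, the map $\Pi_{m,n} \circ \Pi'_{n,i}$ is also a descent. So \eqref{eqn:close} gives
$$d\big(\Pi_{m,n}(\beta'_n), \beta_m\big) = \lim_{i \to \infty} d\big(\Pi_{m,n} \Pi'_{n,i}(\beta_i), \ \Pi_{m,n}(\beta_n)\big) \leq 6C \cdot 2^{-n}.$$
Letting $n \to \infty$, we see that the processes $\beta'_n$ determine every $\beta_m$. The factor map is therefore an isomorphism.
\end{proof}

\section{Finite determination and completely positive entropy}

In this section $X = X_t$ for an arbitrary $t$. We let $x$ be an $L$-valued process that generates $X$, and we let $\mu$ be its law.

\begin{prop} \label{prop:fd}
If $\nu_i$ are free measures on $L^G$ with $\nu_i \to \mu$ and $\liminf_i h_G(L^G,\nu_i) \geq h$, then $\bar d(\mu,\nu_i) \to 0$. In particular, $\mu$ is finitely determined.
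\end{prop}

\begin{proof}
Take $\Psi_n$ from Lemma \ref{lem:basic}(a), and set $\alpha_n = d(x,\Psi_n(\beta_n)) + 2^{-n}$, which tends to $0$. Fix $n$ and let $p$ be the base measure of $B_n$. By Lemma \ref{lem:basic}(b) there are a process $v = (v_n,\ldots,v_m)$ and a finite set $T$ with $\sH(v) < 2\omega_n$ and $\sH(x \given (\beta_n,v) \res T) < \omega_n$. Approximate $\beta_n$ and $v$ by block codes $\Phi(x)$ and $\Gamma(x)$. If the approximations are close enough, then
\begin{gather*}
d(x,\Psi_n \Phi(x)) < \alpha_n, \qquad |\dist(\Phi(x)) - p| < \omega_n, \qquad \sH(\Phi(x)) < h_n + \omega_n, \\
\sH(\Gamma(x)) < 2\omega_n, \qquad \sH\big(x \given (\Phi(x),\Gamma(x)) \res T\big) < \omega_n.
\end{gather*}
Viewed as conditions on the law of $x$, these inequalities define a weak$^*$ neighborhood $U_n$ of $\mu$.

Let $\nu \in U_n$ be free and ergodic, and now let $x$ be the coordinate process of $(L^G,\nu)$. By sub-additivity,
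\begin{equation} \label{eqn:usc}
h_G(L^G,\nu) < h_G(\Phi(x)) + 3\omega_n < h_n + 4\omega_n.
\end{equation}
Suppose in addition that $h_G(L^G,\nu) \geq h_n$. Then $|h_G(\Phi(x)) - h_n| < 3\omega_n$. By (S2) and Theorem \ref{thm:perturb}, there is a process $\beta$ on $(L^G,\nu)$ with law $p^G$ and $d(\beta,\Phi(x)) < 2^{-n}/|T_n|$. Hence $d(x,\Psi_n(\beta)) < 2\alpha_n$. The law of $\Psi_n(\beta)$ is that of $\Psi_n(\beta_n)$, which is within $\alpha_n$ of $\mu$. We have shown that, for free ergodic $\nu$,
\begin{equation} \label{eqn:fd}
\nu \in U_n \text{ and } h_G(L^G,\nu) \geq h_n \quad \Longrightarrow \quad \bar d(\mu,\nu) < 3\alpha_n.
\end{equation}

Now let $\nu'_i$ be a random ergodic component of $\nu_i$. Since $\mu$ is an extreme point of the simplex of invariant measures, $\nu'_i \to \mu$ in probability. By \eqref{eqn:usc}, for every $\epsilon > 0$ the probability that $h_G(L^G,\nu'_i) > h + \epsilon$ tends to $0$. These entropies are bounded by $\log |L|$, and their mean is $h_G(L^G,\nu_i) \geq h - o(1)$. So they converge to $h$ in probability. As $h > h_n$ for every $n$, \eqref{eqn:fd} shows that $\bar d(\mu,\nu'_i) \to 0$ in probability. The conclusion follows from the convexity of $\bar d$.
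\end{proof}

\begin{prop} \label{prop:sofic}
If $G$ is sofic, then $X$ has sofic entropy $h$ for every sofic approximation $\Sigma$. Moreover $\mu$ is finitely determined with respect to the sofic entropy $h_\Sigma$.
\end{prop}

\begin{proof}
For free actions, sofic entropy is at most Rokhlin entropy \cite{AS}. In view of Proposition \ref{prop:fd}, it therefore suffices to show that $h_\Sigma(\mu) \geq h$. Two facts are immediate from Bowen's definition by counting microstates \cite{B10}: $h_\Sigma$ is upper semicontinuous in the law of an $L$-valued process, and adjoining a process $v$ increases it by at most $\sH(v)$.

Choose processes $x_m$ on $B_m$ with $d(x_m,x) \to 0$, and fix $n$. Choose a block code $\Phi$ such that the patch from $\Phi(x)$ to $\beta_n$ has entropy less than $\omega_n$. The same is true with $x_m$ in place of $x$ when $m$ is large. This patch, together with $x_m$ and $v_n,\ldots,v_{m-1}$, generates $B_m$. Hence $h_m = h_\Sigma(B_m) \leq h_\Sigma(x_m) + 3\omega_n$. Letting $m \to \infty$ gives $h_\Sigma(\mu) \geq h - 3\omega_n$, and $n$ is arbitrary.
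\end{proof}

\begin{prop} \label{prop:cpe}
$X$ is CPE$^+$.
\end{prop}

\begin{proof}
Let $\xi$ be a process on $X$ with $\sH(\xi) > 0$. By Lemma \ref{lem:basic}(a), for all large $n$ we have
$$\sH(\beta_n \res T_n \given \xi(1_G)) \leq |T_n| h_n - \sH(\xi)/2.$$
Work in $\Omega = X \times [0,1]^G$, and let $\cF$ be the $\sigma$-algebra of the second factor. Let $V$ be the set of $g$ whose $[0,1]$-coordinate is the smallest one in $g T_n T_n^{-1}$. The set $V$ has density $\theta \geq |T_n|^{-2}$, and the sets $gT_n$ for $g \in V$ are pairwise disjoint.

Let $u$ be the process that records $\beta_n \res gT_n$ at each $g \in V$, records $\beta_n(g)$ at each $g \notin VT_n$, and is blank elsewhere. Then $u$ and $\cF$ determine $\beta_n$, and
$$\sH(u \given \xi, \cF) \leq \theta \big( |T_n| h_n - \sH(\xi)/2 \big) + (1 - \theta |T_n|) h_n \leq h_n - \frac{\sH(\xi)}{2|T_n|^2}.$$
By Lemma \ref{lem:basic}(d) and sub-additivity,
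$$h_n - 2\omega_n \leq h_\Omega(\beta_n \given \cF) \leq h_X(\xi) + h_n - \frac{\sH(\xi)}{2|T_n|^2}.$$
Since $\omega_n \leq 2^{-n} |T_n|^{-2}$, taking $n$ large shows that $h_X(\xi) > 0$.
\end{proof}

\section{The cost of resampling a direct factor}

A \emph{splitting} of an action $X$ is an isomorphism $X \cong Z \times K^G$, where $Z$ is a p.m.p.\ action and $K$ is a finite probability space. Its \emph{entropy} is $\sH(K)$. Given a splitting, put
$$\Omega = Z \times K^G \times K^G \times [0,1]^G.$$
For $0 \leq \theta \leq 1$, define a factor map $f_\theta : \Omega \to X$ as follows. Keep the $Z$-coordinate. At $g \in G$, use the second $K$-symbol if the $[0,1]$-coordinate at $g$ is less than $\theta$, and use the first $K$-symbol otherwise. We record three properties.
\begin{itemize}
\item For each $\theta$, the map $f_\theta$, the unused symbols and the $[0,1]$-coordinates identify $\Omega$ with $X \times (K \times [0,1])^G$.
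\item For each process $\xi$ on $X$, the family $\xi \circ f_\theta$ is $d$-continuous. This follows by approximating $\xi(1_G)$ by a function of $Z$ and finitely many $K$-symbols.
\item The maps $f_0$ and $f_1$ are conditionally independent given $Z$.
\end{itemize}
Cut $[0,1]$ into $M$ closed intervals of equal length. We say that the splitting \emph{has cost at most $M$ for $\xi$} if $d(\xi \circ f_\theta, \xi \circ f_{\theta'}) < c$ whenever $\theta$ and $\theta'$ lie in a common interval. Splittings, their entropies and their costs are carried along by isomorphisms.

Put $s_n = \sH(Y_0) + \cdots + \sH(Y_n)$. The next two lemmas show that the cost of splitting off entropy $s_n$ detects the choice made at level $n$.

\begin{lem} \label{lem:cheap}
Let $\xi$ be a process on $X_t$. For all sufficiently large $n$ with $t_n = 0$, there is a splitting of $X_t$ of entropy $s_n$ that has cost at most $M_n$ for $\xi$.
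\end{lem}

\begin{proof}
For $m > n$, the maps $\pi_{m,j}$ neither read nor alter the coordinates $Y_0,\ldots,Y_n$. So $X_t = Z \times K^G$, where $K = Y_0 \times \cdots \times Y_n$ and $Z$ is the inverse limit of the remaining coordinates of the $B_m$, $m > n$. The process $a_{n+1}$ is a function of $Z$. Since $t_n = 0$, Proposition \ref{prop:step}(iii) shows that $a_n$ is within $\epsilon_n$ of a function of $Z$. Hence
$$d(\beta_n \circ f_\theta, \beta_n \circ f_{\theta'}) \leq |\theta - \theta'| + 2\epsilon_n.$$
Take $\Psi_n$ from Lemma \ref{lem:basic}(a), applied to $\xi$. If $|\theta - \theta'| \leq 1/M_n$, then
$$d(\xi \circ f_\theta, \xi \circ f_{\theta'}) \leq 2 d(\xi,\Psi_n(\beta_n)) + |T_n| (1/M_n + 2\epsilon_n).$$
The right side tends to $0$ as $n \to \infty$.
\end{proof}

\begin{lem} \label{lem:expensive}
If $t_n = k_n$, then every splitting of $X_t$ that has cost at most $M_n$ for $a_1$ has entropy less than $s_n$.
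\end{lem}

\begin{proof}
Let $X = X_t \cong Z \times K^G$ be such a splitting. We first check the hypotheses of Proposition \ref{prop:step}(iv) at each level $i$, for the family $w_\theta = (y_i,a_{i+1}) \circ f_\theta$. The action $\Omega$ has regular spectrum by Lemma \ref{lem:basic}(c). By Lemma \ref{lem:basic}(d) and sub-additivity,
$$h_\Omega(w_\theta) \geq h_\Omega(\beta_{i+1} \circ f_\theta) - s_{i-1} \geq \sH(w_\theta) - 2\omega_{i+1} > \sH(w_\theta) - \gamma_i.$$

Write $a_{i+1} = (b_i,r_i)$, with values in $A_i \times R_i$, and restrict $\theta$ to one of the $M_n$ intervals. Suppose that the processes $a_i \circ f_\theta$ are at pairwise distance less than $c$. By Proposition \ref{prop:step}(iv), the $b_i \circ f_\theta$ are at pairwise distance less than $\epsilon_i$. By Proposition \ref{prop:step}(i), the $r_i \circ f_\theta$ are at pairwise distance less than $2\epsilon_i$. So the $a_{i+1} \circ f_\theta$ are at pairwise distance less than $3\epsilon_i < c$.

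Starting from $i = 1$, induction brings us to level $n$. There $t_n = k_n$, so the process $u = (y_n,b_n)$ moves by less than $\epsilon_n$ on each interval. Thus $d(u \circ f_0, u \circ f_1) \leq M_n \epsilon_n$. By conditional independence and (S4),
$$\sH(u \given Z) = \sH(u \circ f_0 \given Z, u \circ f_1) \leq \phi_{Y_n \times A_n}(M_n \epsilon_n) < \sH(Y_n)/4.$$
The processes $y_0,\ldots,y_{n-1}$, $u$, $r_n$ and $v_{n+1},v_{n+2},\ldots$ generate $X$. Therefore
$$h_X(X \given Z) \leq s_{n-1} + \sH(u \given Z) + \sH(R_n) + 2\omega_{n+1} < s_{n-1} + \tfrac{3}{4} \sH(Y_n) < s_n.$$

It remains to see that $\sH(K) \leq h_X(X \given Z)$. Extend $X = Z \times K^G$ by an independent second copy of $K^G$. Passing to this extension and conditioning on the second copy can only decrease the outer entropy of the first copy relative to $Z$. The factor $Z$ and the second copy together form a copy of $X$ that is independent of the first copy. So the resulting entropy equals $\sH(K)$, by Lemma \ref{lem:basic}(e).
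\end{proof}

\begin{cor} \label{cor:noniso}
If $t_n = 0$ and $t'_n = k_n$ for infinitely many $n$, then $X_t$ and $X_{t'}$ are not isomorphic.
\end{cor}

\begin{proof}
Suppose that there is an isomorphism, and let $\xi$ be the pull-back to $X_t$ of the process $a_1$ on $X_{t'}$. For a large $n$ as in the statement, Lemma \ref{lem:cheap} gives a splitting of entropy $s_n$ and cost at most $M_n$ for $\xi$. Its image in $X_{t'}$ contradicts Lemma \ref{lem:expensive}.
\end{proof}

To finish we use Hjorth's turbulence theorem in the following form \cite[Ch.\ 3]{Hj}. The translation action of $c_0$ on $\R^\N$ is turbulent. Consequently, if a Baire measurable map from $\R^\N$ to countable structures sends sequences that differ by an element of $c_0$ to isomorphic structures, then it sends a comeager set into a single isomorphism class.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each $X_t$ is free and ergodic with entropy $h < \log |L|$, so it is isomorphic to $(L^G,\mu)$ for some $\mu$. The set of pairs $(t,\mu)$ with this property is analytic. By the Jankov--von Neumann theorem \cite[Thm.\ 18.1]{Ke}, there is a selection $t \mapsto \mu_t$ that is measurable for the $\sigma$-algebra generated by the analytic sets. By Lemma \ref{lem:basic}(f) and Propositions \ref{prop:fd}, \ref{prop:sofic} and \ref{prop:cpe}, every $\mu_t$ has all the properties listed in the theorem.

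For $\mathbf{a} \in \R^\N$, define $t(\mathbf{a})$ by $t(\mathbf{a})_n = \min(k_n, \max(0, \lfloor \mathbf{a}_n \rfloor))$. This is a Borel map. Suppose that a Borel map $\Theta$ classifies the measures $\mu_t$ by countable structures. Then $\mathbf{a} \mapsto \Theta(\mu_{t(\mathbf{a})})$ is Baire measurable. If $\mathbf{a} - \mathbf{a}' \in c_0$, then $t(\mathbf{a}) - t(\mathbf{a}')$ is bounded, so the two structures are isomorphic by Lemma \ref{lem:close}. By Hjorth's theorem there is a comeager set $C \subseteq \R^\N$ such that the actions $X_{t(\mathbf{a})}$, for $\mathbf{a} \in C$, are all isomorphic.

By the Baire category theorem there is $\mathbf{a} \in C$ for which $I = \{n : \mathbf{a}_n < 0\}$ is infinite. For the same reason there is $\mathbf{a}' \in C$ with $\mathbf{a}'_n > k_n$ for infinitely many $n \in I$. This contradicts Corollary \ref{cor:noniso}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:continuum}]
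Take $t$ and $t'$ in $\prod_n \{0,k_n\}$. By Lemma \ref{lem:close} and Corollary \ref{cor:noniso}, the actions $X_t$ and $X_{t'}$ are isomorphic if and only if $t$ and $t'$ differ in finitely many places. This gives continuum many isomorphism classes. Since $G$ has full Bernoulli entropy, a Bernoulli shift of Rokhlin entropy $h$ has base entropy $h$ \cite{S2}, and all such shifts are isomorphic \cite{S5}. So at most one of the classes is Bernoulli.
\end{proof}

\section{Groups without full Bernoulli entropy} \label{sec:other}

Let $h_{\sup}$ be the supremum of the finite Rokhlin entropies of free ergodic actions of $G$. Seward proved that $h_G(K^G) = \min(\sH(K), h_{\sup})$ for every finite probability space $K$ \cite{S2}. So if $G$ does not have full Bernoulli entropy, then $h_{\sup} < \infty$.

\begin{prop} \label{prop:notfd}
If $G$ does not have full Bernoulli entropy, then some non-trivial i.i.d.\ measure on a finite alphabet is not finitely determined.
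\end{prop}

\begin{proof}
Take a finite probability space $K$ with $\sH(K) > h_{\sup}$. Let $\mu$ be the i.i.d.\ measure with base $K \times \{0,1\}$, where the second coordinate is a fair bit. Its Rokhlin entropy is $h_{\sup}$.

Given a finite set $T \subseteq G$ and a large integer $N$, greedily choose $F \subseteq G$ of size $N$ so that the sets $tF^{-1}$, for $t \in T$, are disjoint. Define $\sigma$ by $(1-\sigma)^N = 1/2$. Let $x$ be i.i.d.\ with base $K$, and let $S \subseteq G$ be an independent i.i.d.\ set of density $\sigma$. Let $\nu$ be the law of $(x,\mathbf{1}_{SF})$. It is free and ergodic, and it agrees with $\mu$ on the coordinates in $T$.

The Bernoulli shift generated by $(x,\mathbf{1}_S)$ has entropy $h_{\sup}$. By sub-additivity, $x$ has outer entropy at least $h_{\sup} - \sH(\mathbf{1}_S)$ in this shift. The Rokhlin entropy of $\nu$ therefore lies between $h_{\sup} - \sH(\mathbf{1}_S)$ and $h_{\sup}$. So, as $T$ exhausts $G$ and $N \to \infty$, the measures $\nu$ converge to $\mu$ both weak$^*$ and in entropy.

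Now consider any joining of $\mathbf{1}_{SF}$ with an i.i.d.\ fair bit process $y$, and extend it so that $S$ is defined as well. Outside an event of probability $e^{-N/8}$, the process $y$ has at least $N/4$ zeros in $F$. On the other hand, $\mathbf{1}_{SF}$ is identically $1$ on $F$ when $1_G \in S$. Let $\Xi = |S \cap F^{-1}|$, and let $E$ be the event that the two processes differ at $1_G$. We have $\sigma N \leq \log 2$ and $\sigma N \to \log 2$, so $\Exp \Xi^2 \leq 2$. By mass transport, for large $N$,
$$\Exp [ \Xi \, \mathbf{1}_E ] \geq \tfrac{N}{4} (\sigma - e^{-N/8}) \geq \tfrac{1}{6}.$$
The Cauchy--Schwarz inequality gives $\Pb(E) \geq 1/72$. Thus $\bar d(\mu,\nu) \geq 1/72$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:amenable}]
For free actions of amenable groups, Rokhlin entropy is Kolmogorov--Sinai entropy \cite{AS}. So (1) implies (2) and (3) by the theorems of Ornstein and Weiss \cite{OW}. Suppose that $G$ is non-amenable. If it has full Bernoulli entropy, then (2) and (3) fail by Corollary \ref{cor:continuum}. If it does not, then they fail by Proposition \ref{prop:notfd}.
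\end{proof}

\end{document}
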